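\documentclass[12pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\md}{mod}
\newcommand*{\C}{\mathbb C}
\newcommand*{\g}{\mathfrak g}
\newcommand*{\h}{\mathfrak h}
\newcommand*{\M}{\mathcal M}
\newcommand*{\OO}{\mathbb O}
\newcommand*{\pp}{\mathbf p}
\newcommand*{\vv}{\mathbf v}
\newcommand*{\dd}{\mathbf d}
\newcommand*{\git}{/\!\!/}
\newcommand*{\sst}{\theta\mathrm{-ss}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
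\numberwithin{equation}{section}

\title{On the Reducedness of Hamiltonian Reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a representation of a complex reductive group $G$. We prove that the Hamiltonian reduction of $T^*V$ is a reduced and irreducible scheme of the expected dimension if and only if every non-zero element of $\g$ has larger rank on $V$ than on $\g$, and that it is then normal with symplectic singularities. For every flat moment map we compute the multiplicities of the components of the reduction: they count the nilpotent orbits on which the two ranks agree. This gives a necessary and sufficient condition for reducedness, which explains Zhou's theorem on quiver schemes and decides when it extends to another gauge group. We give applications to the equivariant integration formula, to special linear quivers, and to quantization.
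\end{abstract}

\maketitle

\section{Introduction}

Many spaces in geometric representation theory are Hamiltonian reductions of cotangent bundles of representations. Nakajima's quiver varieties and hypertoric varieties are of this form, and so is the Higgs branch of any gauge theory with eight supercharges whose matter consists of full hypermultiplets. The construction produces a scheme, and it is a basic problem to decide when this scheme is a variety.

Let $G$ be a complex reductive group, not necessarily connected, and let $V$ be a finite dimensional representation of $G$. The moment map $\mu:T^*V=V\oplus V^*\to\g^*$ is given by $\langle\mu(x,\phi),\xi\rangle=\phi(\xi x)$. Let $Z=(\g^*)^G$, and let $\Theta$ be the group of characters of $G$, written additively.

\begin{definition}
For $(\theta,\lambda)\in\Theta\times Z$, the Hamiltonian reduction and its universal family are the GIT quotients
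\begin{align}
\M^\theta_\lambda(G,V):=\mu^{-1}(\lambda)^{\sst}\git G,\qquad \M^\theta_Z(G,V):=\mu^{-1}(Z)^{\sst}\git G
\end{align}
of the scheme-theoretic preimages. We omit $\theta$ when it is zero, and $(G,V)$ when it is understood. The expected dimension of $\M^\theta_\lambda$ is $2\pp$, where
\begin{align}
\pp=\pp(G,V):=\dim V-\dim G.
\end{align}
\end{definition}

The scheme structure matters in the computation of K-theoretic partition functions. If $\mu$ is flat, the Koszul complex shows that the Hilbert series of $\M_0$ is the integral
\begin{align}\label{eqn: integral}
\int_K\frac{\det(1-t^2g\mid\g)}{\det(1-tg\mid T^*V)}\,dg
\end{align}
over a maximal compact subgroup $K\subset G$. This counts functions on a variety only if $\M_0$ is reduced. Higgs branches with nilpotent functions, or with several components, do occur \cite{BCGHZ}.

For quivers, Crawley-Boevey characterized the flatness of $\mu$ and proved that the underlying reduced scheme is normal \cite{CB1,CB2}. Extending \cite{CB1,GG,BS}, Zhou proved that a quiver scheme is reduced whenever $\mu$ is flat \cite{Zhou}. He also raised the question for other Hamiltonian reductions, and pointed out that Choy's example of $\mathrm{SO}(3)$-instantons \cite{Choy} rules out a direct generalization. For tori the reduction is always normal \cite{Bul}. For general groups, the results we know of are sufficient conditions which ask $V$ to be large. Herbig, Schwarz and Seaton proved that $\M_0$ has symplectic singularities if $V$ is $3$-large \cite{HSS}, and Fu and Liu weakened this to $2$-large \cite{FL}. Reducible or non-reduced examples can be found in \cite{Bec,BLLT,GS}.

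In this paper we give necessary and sufficient conditions, valid for all $G$ and $V$. They are expressed through the function
\begin{align}
\delta(\xi)=\delta_V(\xi):=\dim \xi V-\dim[\xi,\g],\qquad \xi\in\g .
\end{align}

\begin{mainthm}\label{thm: A}
The following are equivalent.
\begin{itemize}
\item[(1)] $\delta(\xi)>0$ for every non-zero $\xi\in\g$.
\item[(2)] The scheme $\M_0$ is reduced and irreducible of dimension $2\pp$.
\item[(3)] The moment map is flat and $\M_0$ is normal.
\item[(4)] The moment map is flat, and for all $(\theta,\lambda)\in\Theta\times Z$ the scheme $\M^\theta_\lambda$ is an irreducible normal variety of dimension $2\pp$ with symplectic singularities.
\end{itemize}
\end{mainthm}

Inequalities like (1) go back to the work of Andreev, Vinberg and Elashvili on generic stabilizers \cite{AVE}. If $V$ is $2$-large then $\mu^{-1}(0)$ is a reduced and irreducible complete intersection \cite{FL}, so these conditions hold. They also allow $\mu^{-1}(0)$ to be reducible and every stabilizer of a closed orbit in it to have positive dimension, as happens for quivers.

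When $\mu$ is flat, condition (1) can fail only in one way: there is a non-zero nilpotent $e$ with $\delta(e)=0$. We call a nilpotent element $e$, and its orbit, \emph{balanced} if $\delta(e)=0$. Thus $0$ is balanced. Our second theorem shows that balanced orbits govern the scheme structure.

\begin{mainthm}\label{thm: B}
Assume that $\mu$ is flat, and let $(\theta,\lambda)\in\Theta\times Z$.
\begin{itemize}
\item[(1)] $\M^\theta_\lambda$ has pure dimension $2\pp$ and no embedded components. Let $Y$ be an irreducible component, and let $H$ be the stabilizer of the closed orbit over a general point of $Y$. Then the multiplicity of $Y$ is the number of $H$-orbits of balanced nilpotent elements in $\h$.
\item[(2)] Each balanced nilpotent orbit $\OO\subset\g$ determines an irreducible component $Y_\OO$ of $\M_\lambda$ and an integer $n_\OO\ge1$, and the fundamental cycle of $\M_\lambda$ is
\[ [\M_\lambda]=\sum_{\OO\ \mathrm{balanced}}n_\OO\,[Y_\OO]. \]
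\end{itemize}
\end{mainthm}

For a nilpotent $e$, let $L_e\subset G$ be the connected subgroup generated by an $\mathfrak{sl}_2$-triple through $e$. Recall that the modality $\md(G,V)$ is the largest number of parameters in a family of orbits, that is, the maximum over $r$ of $\dim\{x:\dim Gx=r\}-r$.

\begin{maincor}\label{cor: C}
Assume that $\mu$ is flat.
\begin{itemize}
\item[(1)] $\M^\theta_\lambda$ is normal at a point if and only if the Lie algebra of the stabilizer of the closed orbit over it contains no non-zero balanced nilpotent element.
\item[(2)] $\M_0$ is reduced if and only if $\md(Z_G(L_e),V^{L_e})<\pp$ for every non-zero balanced nilpotent $e$.
\end{itemize}
\end{maincor}

For a quiver with flat moment map only $0$ is balanced, and we recover Zhou's theorem (see \ref{subsec: quivers}). For $G=\SL_2\times\C^\times$ there is already a flat moment map with $\M_0=\Spec\C[\epsilon]/(\epsilon^2)$ (see \ref{subsec: examples}).

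\begin{remark}\label{rmk: finite}
Condition (1) of Theorem \ref{thm: A} is a finite check: it suffices that the center of $\g$ act faithfully and that $\delta>0$ on the non-zero nilpotent orbits. Indeed, if $\xi$ is neither central nor nilpotent, then the closure of $G\cdot\C^\times\xi$ meets the nilpotent cone in codimension one. So it contains a nilpotent $e\ne0$ with $\dim Ge=\dim G\xi$, and $\delta(e)\le\delta(\xi)$ by semicontinuity of the rank.
\end{remark}

\begin{remark}
We do not describe the scheme structure when $\mu$ is not flat, and we treat only symplectic representations of the form $T^*V$. Theorem \ref{thm: B} needs the latter restriction. For $\SL_2$ acting on $\C^2\otimes\C^3$, the moment map is flat and the reduction is the scheme $\{X\in\mathfrak{so}_3:X^2=0\}$. It has length four, whereas $\mathfrak{sl}_2$ has two nilpotent orbits.
\end{remark}

The sections are arranged as follows.

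Section \ref{sec: prelim} collects preliminaries: transverse slices, a dimension estimate, and a comparison of stability conditions which adapts an argument of \cite{Zhou}.

Section \ref{sec: B} proves Theorem \ref{thm: B}. The main step is Proposition \ref{prop: count}. It sorts the components of a general fiber of $\mu^{-1}(\lambda)\to\M_\lambda$ by maximal tori of stabilizers, and shows that the number with trivial torus can be computed on a slice. Multiplicities are then found by deforming $\lambda$. The link between the moment map and indecomposable quiver representations in \cite{CB1,CBV} is the model for this argument.

Section \ref{sec: A} proves Theorem \ref{thm: A} and Corollary \ref{cor: C} by induction on $\dim G$. Section \ref{sec: applications} contains applications and examples.

\section{Preliminaries on Hamiltonian Reductions}\label{sec: prelim}

We write $\pi:\mu^{-1}(\lambda)^{\sst}\to\M^\theta_\lambda$ for the quotient map and $\omega$ for the symplectic form. A \emph{$G$-component} of a $G$-variety is the union of a $G$-orbit of irreducible components. The variety is \emph{$G$-irreducible} if it has exactly one $G$-component. An element of $\g$ is called nilpotent if it lies in $[\g,\g]$ and is ad-nilpotent.

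\subsection{Transverse slices}
The next lemma is standard; see \cite[Section 4]{CB2} and \cite{BS,HSS}. We recall the argument, since we need it for schemes and we need the slice to be a cotangent bundle.

\begin{lemma}\label{lem: slice}
Let $m\in\M^\theta_\lambda$, let $Gz$ be the closed orbit in $\mu^{-1}(\lambda)^{\sst}$ over $m$, and let $H=G_z$. Then $H$ is reductive, $\lambda$ vanishes on $\h$, $\theta$ is trivial on $H^\circ$, and there is an $H$-module $W$ with
\begin{align}\label{eqn: slice}
T^*V\cong T^*W\oplus T^*(\g/\h)\quad\text{as $H$-modules.}
\end{align}
Let $\hat\mu$ be the moment map of any such $(H,W)$. Then the $G$-schemes $\mu^{-1}(\lambda)^{\sst}$ and $G\times^H\hat\mu^{-1}(0)$ become isomorphic over a common \'etale neighborhood of $m\in\M^\theta_\lambda$ and $0\in\M_0(H,W)$.
\end{lemma}

\begin{proof}
The group $H$ is reductive by Matsushima's theorem. The assertions on $\lambda$ and $\theta$ follow from $\h z=0$ and from semistability. Since $\lambda$ is $G$-invariant, $\g z$ is isotropic. Choose an $H$-stable decomposition $T^*V=\g z\oplus E\oplus N$, where $E$ is isotropic and dual to $\g z$, and $N=(\g z\oplus E)^\perp$. A symplectic $H$-module has the form $T^*W$ exactly when each irreducible summand of symplectic type has even multiplicity, and its symplectic form is unique up to isomorphism. This gives \eqref{eqn: slice}, with $N\cong T^*W$.

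Write $\g=\h\oplus\mathfrak l$ as an $H$-module, and restrict the equations $\mu=\lambda$ to $z+E+N$. The equations indexed by $\h$ say that the $N$-component lies in $\hat\mu^{-1}(0)$. Those indexed by $\mathfrak l$ define an $H$-stable subscheme whose projection to $N$ is \'etale at $z$, because their differential restricts to an isomorphism $E\to\mathfrak l^*$. Now apply Luna's fundamental lemma \cite{Luna1} to this projection and to $G\times^H(z+E+N)\to T^*V$.
\end{proof}

We call $(H,W)$ a \emph{slice} at $m$, and we always write $W=W^H\oplus W_1$. By \eqref{eqn: slice},
\begin{align}\label{eqn: inherit}
\pp(H,W)=\pp(G,V),\qquad \delta_W=\delta_{W_1}=\delta_V|_\h .
\end{align}
Moreover $\M_0(H,W)=T^*W^H\times\M_0(H,W_1)$. The connected components of the loci in $\M^\theta_\lambda$ where the conjugacy class of $H$ is fixed are called \emph{leaves}. There are finitely many, and the leaf through $m$ is smooth of dimension $2\dim W^H$.

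We will also use the following theorem of Luna.

\begin{lemma}[\cite{Luna2}]\label{lem: Luna}
Let $L\subset G$ be a reductive subgroup. The morphism $(T^*V)^L\git N_G(L)\to T^*V\git G$ is finite. For $z\in(T^*V)^L$, the orbit $Gz$ is closed if and only if $N_G(L)z$ is closed.
\end{lemma}

\subsection{Dimension and flatness}
The fiber of $\mu^{-1}(0)\to V$ over $x$ is $(\g x)^\perp$. This gives the familiar formula (cf.\ \cite{Pan})
\begin{align}\label{eqn: modality}
\dim\mu^{-1}(0)=\dim V+\md(G,V).
\end{align}
The next lemma rests on the well-known isotropy of the null fiber (cf.\ \cite{CB2,HSS}).

\begin{lemma}\label{lem: dimension}
Let $(H,W)$ be a slice at $m\in\M^\theta_\lambda$.
\begin{itemize}
\item[(1)] $\dim\pi^{-1}(m)\le\dim V-\dim W^H$.
\item[(2)] Suppose that $m$ is a general point of an irreducible component $Y$. Then $\dim Y=2\dim W^H$, and $H$ has finitely many orbits in $W_1$. The fiber $\pi^{-1}(m)$ has pure dimension $\dim V-\frac12\dim Y$, and its $G$-components are in bijection with these orbits. The multiplicity of $Y$ is the length of $\M_0(H,W_1)$.
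\item[(3)] Every irreducible subvariety $C\subset\mu^{-1}(\lambda)^{\sst}$ satisfies $\dim C\le\dim V+\frac12\dim\pi(C)$. If $\M^\theta_\lambda$ is non-empty, then $\dim\mu^{-1}(\lambda)^{\sst}=\dim V+\frac12\dim\M^\theta_\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hat\mu_1$ be the moment map of $T^*W_1$. By Lemma \ref{lem: slice}, $\pi^{-1}(m)\cong G\times^HF$, where $F$ is the intersection of $\hat\mu_1^{-1}(0)$ with the null cone. By the Hilbert--Mumford criterion, $F$ is a finite union of sets $H\cdot(P\cap\hat\mu_1^{-1}(0))$, where $P$ is the sum of the positive weight spaces of a cocharacter. The subspace $P$ is isotropic, and vectors tangent to $H$-orbits are $\omega$-orthogonal to vectors tangent to $\hat\mu_1^{-1}(0)$. By generic smoothness these sets are isotropic, so $\dim F\le\dim W_1$. Since $\dim G/H+\dim W=\dim V$, we get (1).

In (2) the leaf through $m$ is open, so $\M_0(H,W_1)$ is supported at one point and $F=\hat\mu_1^{-1}(0)$. By (1) and \eqref{eqn: modality}, $W_1$ has modality zero, hence finitely many orbits. So $F$ is the union of their conormal bundles, and (2) follows.

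For (3), let a general point of $\pi(C)$ lie on a leaf of dimension $2s$. Then $\dim C\le\dim\pi(C)+\dim V-s$ by (1), and $\dim\pi(C)\le2s$. This is the inequality. The equality follows from it and (2).
\end{proof}

\begin{corollary}\label{cor: flat}
We have $\dim\M_0=2\md(G,V)\ge2\pp$, with equality if and only if $\mu$ is flat. If $\mu$ is flat, then every $\M^\theta_\lambda$ has pure dimension $2\pp$ and no embedded components, and every slice has a flat moment map.
\end{corollary}

\begin{proof}
As $\mu$ is homogeneous, $\dim\mu^{-1}(0)\ge\dim V+\pp$, with equality exactly when $\mu$ is flat. The first claim follows from \eqref{eqn: modality} and Lemma \ref{lem: dimension}(3). If $\mu$ is flat, then $\mu^{-1}(\lambda)^{\sst}$ is Cohen--Macaulay of pure dimension $\dim V+\pp$. By Lemma \ref{lem: dimension}(3), $\dim\M^\theta_\lambda\le2\pp$ and each component of $\mu^{-1}(\lambda)^{\sst}$ has an image of dimension $2\pp$. Every associated point of $\M^\theta_\lambda$ is the image of an associated point of $\mu^{-1}(\lambda)^{\sst}$, which proves the second claim. Finally a slice has $\dim\M_0(H,W)=2\pp=2\pp(H,W)$.
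\end{proof}

\subsection{Symplectic form and change of stability}
If $\mu$ is flat, then $\M^\theta_Z$ is flat over $Z$ with fibers $\M^\theta_\lambda$, since $G$ is reductive.

\begin{lemma}\label{lem: symplectic}
Suppose that $\mu$ is flat and $\M^\theta_\lambda$ is normal. Then its Poisson bracket is non-degenerate on the smooth locus. If it also has rational singularities, then it has symplectic singularities.
\end{lemma}

\begin{proof}
In the notation of the proof of Lemma \ref{lem: slice}, the differentials at $z$ of local $G$-invariant functions span $((E\oplus N)^*)^H$. The Poisson pairing on this space has rank $2\dim W^H$. So the bracket has rank $2\pp$ on the open leaves. The other leaves have codimension at least two, which gives the first claim. The canonical sheaf is therefore trivial, so rational singularities are Gorenstein. The second claim is then Namikawa's criterion \cite[Theorem 6]{Nam}: a variety with rational Gorenstein singularities and a symplectic form on its smooth locus has symplectic singularities.
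\end{proof}

\begin{lemma}\label{lem: variation}
Suppose that $\mu$ is flat, that $\M_Z$ is normal, and that $\M^\theta_\lambda$ is normal with rational singularities for every $\lambda\in Z$. Then $R\Gamma(\M^\theta_\lambda,\mathcal O)=\C[\M_\lambda]$ for every $\lambda$. In particular $\M_\lambda$ is normal.
\end{lemma}

\begin{proof}
Only finitely many conjugacy classes of groups $H$ stabilize points with closed orbit in $T^*V$. If $\theta$ is non-trivial on $H^\circ$, then the $\lambda\in Z$ vanishing on $\h$ form a subspace which does not contain $d\theta$. For $\lambda$ outside these subspaces, every closed orbit in $\mu^{-1}(\lambda)$ is $\theta$-semistable, hence so is every point. Thus the projective morphism $\rho:\M^\theta_Z\to\M_Z$ is an isomorphism over a dense open subset of $Z$. By flatness it is birational, and so $\rho_*\mathcal O=\mathcal O$.

A flat family over a smooth base whose fibers have rational singularities has rational singularities \cite{Elk1}, and this applies to $\M^\theta_Z$. The $\pp$-th power of the Poisson bivector trivializes its relative anticanonical sheaf outside codimension two. Hence its canonical sheaf is trivial, and $R^i\rho_*\mathcal O=0$ for $i>0$ by Grauert--Riemenschneider vanishing. Both families are flat over $Z$, so derived base change to $\lambda$ gives the result.
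\end{proof}

\section{Proof of Theorem \ref{thm: B}}\label{sec: B}

\subsection{Types of orbits}\label{subsec: types}
The \emph{type} of $x\in V$ is the conjugacy class of a maximal torus of $G_x$. It is trivial exactly when $\g_x$ consists of nilpotent elements; for a quiver this means that $x$ is indecomposable. Each type is represented by the identity component of an intersection of kernels of weights of $V$. So finitely many types occur, and the type is a constructible function of $x$. If $G$ has finitely many orbits in $V$, we let $u(G,V)$ be the number of orbits of trivial type.

For a torus $A\subset G$ put $G_A=N_G(A)/A$. Maximal tori of $G_x$ are conjugate, so intersecting with $V^A$ gives a bijection
\begin{align}\label{eqn: orbits}
\{\text{$G$-orbits of type $A$ in $V$}\}\longleftrightarrow\{\text{$G_A$-orbits of trivial type in $V^A$}\}.
\end{align}

We partition $V$ into finitely many smooth, locally closed, $G$-irreducible subvarieties $S$, called \emph{strata}, on which the orbit dimension and the type are constant. We require in addition that, for $S$ of type $A$, the smooth variety $S^A$ be $G_A$-irreducible and
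\begin{align}\label{eqn: tangent}
T_xS=\g x+T_xS^A\qquad\text{for all }x\in S^A .
\end{align}
Both conditions hold after shrinking $S$: the first by \eqref{eqn: orbits}, and the second by generic smoothness of $G\times S^A\to S$. So such a partition exists by Noetherian induction. Put $\md S=\dim S-\dim Gx$ for $x\in S$. By \eqref{eqn: tangent}, $\md S^A=\md S$. The varieties $S^A$, for $S$ of type $A$, can be taken as the strata of trivial type for $(G_A,V^A)$.

For $\lambda\in Z$ let $C_S=\mu^{-1}(\lambda)\cap(S\times V^*)$. It is non-empty exactly when $\lambda$ vanishes on the stabilizers $\g_x$, $x\in S$. Since $\lambda$ kills nilpotent elements, this means that $\lambda$ vanishes on $\operatorname{Lie}A$. In that case $C_S$ is an affine bundle over $S$, of dimension $\dim V+\md S$.

\begin{lemma}\label{lem: nilpotent}
Assume that $\mu$ is flat. Then $\delta(\xi)\ge0$ for all $\xi\in\g$, and $\delta(\xi)>0$ unless $\xi$ is nilpotent. The balanced nilpotent orbits are in bijection with the strata $S$ of trivial type with $\md S=\pp$.
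\end{lemma}

\begin{proof}
Let $I=\{(\xi,x)\in\g\times V:\xi x=0\}$. Its part $I_S$ over a stratum $S$ is a vector bundle of total dimension $\dim G+\md S$. Since $\md(G,V)=\pp$, we have $\dim I=\dim V$, and the $G$-components of this dimension are the closures of the $I_S$ with $\md S=\pp$. Such a component consists of pairs with $\xi$ nilpotent exactly when $S$ has trivial type.

On the other hand, the part of $I$ over an adjoint orbit $G\xi$ is $G$-irreducible of dimension $\dim V-\delta(\xi)$. So $\delta\ge0$. If $\xi$ is not nilpotent, its multiples fill a one-parameter family of orbits, so $\delta(\xi)\ge1$. There are finitely many nilpotent orbits, and comparing the two descriptions of $I$ gives the bijection.
\end{proof}

\subsection{Components of a general fiber}
Here $\theta=0$, and $\mu$ is \emph{not} assumed to be flat, because the induction passes through the pairs $(G_A,V^A)$. The type of a $G$-component of $\pi^{-1}(m)$ is the type of $x$ for a general point $(x,\phi)$ of it.

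\begin{proposition}\label{prop: count}
Let $d\ge0$ be an integer with $\dim\M_\lambda\le2d$. For all $m\in\M_\lambda$ outside a closed subset of dimension less than $2d$, and for every slice $(H,W)$ at $m$, the fiber $\pi^{-1}(m)$ has exactly $u(H,W_1)$ $G$-components of trivial type.
\end{proposition}

\begin{proof}
We use induction on $\dim G$. In this proof, ``general'' means outside a closed subset of dimension less than $2d$. Call a stratum $S$ \emph{top} if $C_S\ne\emptyset$ and $\md S=d$. By Lemma \ref{lem: dimension}(3), $\dim\mu^{-1}(\lambda)\le\dim V+d$. So for top $S$ the closure of $C_S$ is a $G$-component of $\mu^{-1}(\lambda)$.

\medskip\noindent\textbf{Step 1. Components as equivalence classes.}
Let $S$ be top. Call two points of $C_S$ equivalent if their images in $T^*S$ lie in one $G$-orbit. The class of $(x,\phi)$ is then
\[ G\cdot\{(x,\phi+\eta):\eta\in(T_xS)^\perp\}. \]
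We claim that $\pi$ is constant on classes. Let $f\in\C[T^*V]^G$. Its Hamiltonian vector field kills the components of $\mu$, so it is tangent to every irreducible component of $\mu^{-1}(\lambda)$, and hence to $C_S$. The $V$-component of this vector field at a point $(x,\phi)\in C_S$ therefore lies in $T_xS$. This says that the derivative of $f$ along each $\eta\in(T_xS)^\perp$ vanishes, and the claim follows.

Each class is constructible and $G$-irreducible, of dimension at least $\dim Gx+\operatorname{codim}S=\dim V-d$. For general $m$, the fiber $\pi^{-1}(m)$ has pure dimension $\dim V-d$ by Lemma \ref{lem: dimension}(2). If $S$ is not top, then $C_S$ meets this fiber in smaller dimension. Since classes are disjoint, taking closures gives a bijection from the classes over $m$ to the $G$-components of $\pi^{-1}(m)$.

\medskip\noindent\textbf{Step 2. Passing to fixed points.}
Let $A$ be a non-trivial torus with $\lambda|_{\operatorname{Lie}A}=0$. Then $\lambda$ defines a parameter for $G_A$, and the corresponding fiber of the moment map of $T^*V^A$ is $\mu^{-1}(\lambda)^A$ as a set. By Lemma \ref{lem: Luna}, the map
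\[ \M':=\M_\lambda(G_A,V^A)\longrightarrow\M_\lambda \]
is finite. In particular $\dim\M'\le2d$, and all points over a general $m$ are general.

Let $S$ be a top stratum of type $A$. We claim that the inclusion $C_{S^A}\subset C_S$ induces a bijection on classes. It respects equivalence, since an $A$-invariant covector which kills $T_xS^A$ kills $T_xS$. A class in $C_S$ contains a point $(x,\phi)$ with $x\in S^A$. By \eqref{eqn: tangent}, every non-trivial $A$-weight space of $T_xS$ has the form $\g_\chi x$, where $\g_\chi$ is a non-trivial weight space of $\g$. As $\phi(\xi x)=\lambda(\xi)=0$ for $\xi\in\g_\chi$, the restriction $\phi|_{T_xS}$ is $A$-invariant. So we may replace $\phi$ by its $A$-invariant part, which proves surjectivity.

For injectivity, suppose that $g\in G$ carries $y_1$ to $y_2$, where $y_1,y_2\in T^*S$ are the images of two points of $C_{S^A}$. Both $A$ and $gAg^{-1}$ are maximal tori of $G_{y_2}$, since they fix $y_2$ and are maximal in the stabilizer of its base point. They are therefore conjugate in $G_{y_2}$, and we may take $g\in N_G(A)$. This proves the claim.

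Applying Step 1 to $(G,V)$ and to $(G_A,V^A)$, we conclude the following for general $m$. The $G$-components of type $A$ in $\pi^{-1}(m)$ correspond to the $G_A$-components of trivial type in the fibers over those $m'\in\M'$ which map to $m$.

\medskip\noindent\textbf{Step 3. Comparison with the slice.}
Let $Gz$ be the closed orbit over a general $m$, with $H=G_z$. By Lemma \ref{lem: Luna}, the points $m'$ over $m$ correspond to the $N_G(A)$-orbits in $(Gz)^A$. These in turn correspond to the $H$-conjugacy classes of tori $A'\subset H$ which are conjugate to $A$ in $G$. Taking $A'$-invariants in \eqref{eqn: slice} shows that $(H_{A'},W^{A'})$ is a slice at the point $m'$ attached to $A'$. Since $m$ and $m'$ are general, both $W^H$ and the $H_{A'}$-invariants of $W^{A'}$ have dimension $d$. So the complement of the invariants in $W^{A'}$ is $W_1^{A'}$.

By induction, the fiber over $m'$ has $u(H_{A'},W_1^{A'})$ components of trivial type. By \eqref{eqn: orbits} this is the number of $H$-orbits of type $A'$ in $W_1$. Summing over $m'$, we find that $\pi^{-1}(m)$ has as many $G$-components of type $A$ as $W_1$ has $H$-orbits whose type is conjugate to $A$ in $G$. If $\lambda|_{\operatorname{Lie}A}\neq0$, both numbers are zero.

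Only finitely many conjugacy classes of tori occur on either side, so for general $m$ this holds for all non-trivial $A$ at once. By Lemma \ref{lem: dimension}(2), the total number of $G$-components equals the total number of $H$-orbits. Hence the numbers of trivial type agree as well.
\end{proof}

\subsection{Case of $\pp=0$}
If $\pp=0$, then by Corollary \ref{cor: flat} the moment map is flat exactly when $G$ has finitely many orbits in $V$. In this case $\M_0$ is supported at one point.

\begin{proposition}\label{prop: length}
If $\pp=0$ and $\mu$ is flat, then $\M_0(G,V)$ has length $u(G,V)$.
\end{proposition}

\begin{proof}
We use induction on $\dim G$. If $\dim G=0$ then $V=0$ and both numbers are $1$. Otherwise let $\lambda\in Z$ be the trace of $\g$ on $V$. We claim that $\lambda\ne0$. Since $V$ has an open orbit and $\dim V=\dim G$, the determinant of the map $\xi\mapsto\xi x$ is a non-constant polynomial in $x$. It is $G^\circ$-semi-invariant of weight $\pm\lambda$, and it cannot be invariant because of the open orbit.

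The coordinate ring of $\mu^{-1}(\C\lambda)\git G$ is a flat graded module over the coordinate ring of the line $\C\lambda$, with finite dimensional fiber at $0$. It is therefore free of finite rank, and $\M_0$ and $\M_\lambda$ have the same length.

Let $(H,W)$ be a slice at $m\in\M_\lambda$. It has $\pp=0$, a flat moment map, and $W=W_1$. Also $\dim H<\dim G$, because $\lambda$ vanishes on $\h$. By induction $\M_\lambda$ has length $u(H,W)$ at $m$. By Proposition \ref{prop: count} with $d=0$, this is the number of $G$-components of trivial type in $\pi^{-1}(m)$. Summing over $m$, the length of $\M_\lambda$ is the number of $G$-components of trivial type in $\mu^{-1}(\lambda)$. These are the closures of the varieties $C_S$, where $S$ is an orbit of trivial type, and there are $u(G,V)$ of them.
\end{proof}

\subsection{General case}

\begin{proof}[Proof of Theorem \ref{thm: B}]
The first sentence of (1) is in Corollary \ref{cor: flat}. Let $(H,W)$ be a slice at a general point $m$ of $Y$. By Lemma \ref{lem: dimension}(2), $\dim W^H=\pp$. So $\pp(H,W_1)=0$, and $W_1$ has finitely many orbits. By the same lemma and Proposition \ref{prop: length}, the multiplicity of $Y$ is $u(H,W_1)$. By Lemma \ref{lem: nilpotent} for $(H,W_1)$ and \eqref{eqn: inherit}, this is the number of balanced nilpotent $H$-orbits in $\h$. This proves (1).

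For (2), let $\OO$ be balanced and let $S$ be the corresponding stratum of Lemma \ref{lem: nilpotent}. Then $C_S$ is non-empty of dimension $\dim V+\pp$. By Lemma \ref{lem: dimension}(3) it dominates an irreducible component of $\M_\lambda$, which we call $Y_\OO$. Let $n_\OO$ be the number of $G$-components of a general fiber of $C_S\to Y_\OO$. By Proposition \ref{prop: count}, the multiplicity $u(H,W_1)$ of a component $Y$ is the number of $G$-components of trivial type in $\pi^{-1}(m)$. By Step 1 of the proof of that proposition, this number is the sum of the $n_\OO$ with $Y_\OO=Y$.
\end{proof}

\section{Proof of Theorem \ref{thm: A}}\label{sec: A}

\subsection{Equivalence of (1) and (2)}\label{subsec: integral}
Assume (1), and suppose that $\mu$ is not flat. Then $\M_0$ has a component of dimension $2d>2\pp$. A slice at a general point of it has $\dim W_1=\dim H+\pp-d<\dim H$, and $W_1$ contains an open orbit $Hw$. Choose $\xi\ne0$ in $\h_w$. Then
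\[ \xi W_1=\xi\,\h w=[\xi,\h]\,w, \]
so $\delta(\xi)\le0$ by \eqref{eqn: inherit}. This contradiction shows that $\mu$ is flat. Since only $0$ is balanced, Theorem \ref{thm: B}(1) shows that $\M_\lambda$ is reduced of dimension $2\pp$, and Theorem \ref{thm: B}(2) shows that it is irreducible. This holds for every $\lambda$, and in particular it gives (2).

Conversely, assume (2). Then $\mu$ is flat by Corollary \ref{cor: flat}, and $\sum n_\OO=1$ in Theorem \ref{thm: B}(2). So only $0$ is balanced, and (1) follows from Lemma \ref{lem: nilpotent}.

\subsection{Case of semisimple $G$ and $\pp=1$}
One case of normality has to be treated directly.

\begin{lemma}\label{lem: surface}
If $G$ is connected and semisimple, $\pp=1$, and (1) holds, then $\M_0$ is a surface $\{ab=c^k\}\subset\C^3$ with $k\ge1$.
\end{lemma}

\begin{proof}
By flatness $\md(G,V)=1$, so general orbits have finite stabilizers and codimension one. Since $G$ has no characters, $\C(V)^G$ is the fraction field of $\C[V]^G$. The latter is thus a normal graded domain of dimension one, so $\C[V]^G=\C[f]$ with $f$ homogeneous of some degree $k$.

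The group $G\times\C^\times$ has an open orbit in $V$ with finite stabilizer. This orbit is affine, so its complement is a hypersurface. The equation of the hypersurface is homogeneous and $G$-invariant, so the open orbit is $\{f\neq0\}$. Over this set $\mu^{-1}(0)$ is the line bundle spanned by $df$, and $c(x,\phi)=\phi(x)$ is a fiber coordinate. The ring $R=\C[\M_0]$ is a domain by \ref{subsec: integral}, and therefore
\[ R\subset R[f^{-1}]=\C[f^{\pm1},c]. \]

Grade $R$ by the degrees in $x$ and in $\phi$. The monomial $f^ic^j$ has bidegree $(ki+j,j)$, so $R$ is spanned by monomials with $j\ge0$ and $ki+j\ge0$. There is a non-zero invariant of degree $k$ on $V^*$, and it is non-zero in $R$ because $\{0\}\times V^*\subset\mu^{-1}(0)$. By its bidegree it is a multiple of $f^{-1}c^k$. Hence $R=\C[f,f^{-1}c^k,c]$.
\end{proof}

\subsection{General case}

\begin{proposition}\label{prop: normal}
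If (1) holds, then $\M_0$ is normal with rational singularities.
\end{proposition}

\begin{proof}
We use induction on $\dim G$. The conclusion passes to finite quotients and to products with affine spaces, so we may assume that $G$ is connected and $V^G=0$. If $\pp=0$, then $\M_0$ is a reduced point by \ref{subsec: integral}. So let $\pp\ge1$.

Every slice satisfies (1), by \eqref{eqn: inherit}. At every point of every $\M^\theta_\lambda$, other than the vertex $o$ of $\M_0$, the group $H$ has smaller dimension than $G$. By induction $\M^\theta_\lambda$ is normal with rational singularities at all these points. It remains to treat $o$.

\medskip\noindent\textbf{Normality.}
If $\pp=1$ and $Z=0$, use Lemma \ref{lem: surface}. Otherwise $\pp+\dim Z\ge2$, and we argue as in \cite[Section 7]{CB2}. The scheme $\M_Z\setminus\{o\}$ is flat over $Z$ with normal fibers, so it is normal. The scheme $\mu^{-1}(Z)$ is Cohen--Macaulay of dimension $\dim V+\pp+\dim Z$. The fiber over $o$ has dimension at most $\dim V$ by Lemma \ref{lem: dimension}(1), hence codimension at least two. Regular functions extend across it, so
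\[ \C[\M_Z]=\Gamma(\M_Z\setminus\{o\},\mathcal O), \]
and $\M_Z$ is normal. If $Z=0$ we are done. If $Z\ne0$, choose a non-trivial character $\theta$. Then Lemma \ref{lem: variation} applies and shows that $\M_0$ is normal.

\medskip\noindent\textbf{Rational singularities.}
By Lemma \ref{lem: symplectic}, the canonical sheaf of $\M_0$ is generated by the $\pp$-th power $\sigma$ of the symplectic form. It has weight $2\pp>0$ for the action of $\C^\times$ which scales $T^*V$. Recall that a top form extends to a resolution if and only if it is locally square integrable. So $\sigma$ is locally square integrable away from $o$.

Choose homogeneous generators $f_i$ of $\C[\M_0]$, and put $r=\max|f_i|^{1/\deg f_i}$. The integral of $|\sigma|^2$ over the compact set $\{1/2\le r\le1\}$ is finite. The integral over $\{2^{-n-1}\le r\le2^{-n}\}$ is $2^{-4\pp n}$ times as large. Summing over $n$ shows that $\sigma$ is square integrable near $o$. Thus $\M_0$ has canonical singularities, and these are rational \cite{Elk2}.
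\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: A}]
We have shown that (1) and (2) are equivalent. Clearly (4) implies (3). Condition (3) implies (2), by Corollary \ref{cor: flat} and because a cone is connected.

Assume (1). Proposition \ref{prop: normal}, applied to slices, shows that every $\M^\theta_\lambda$ is normal with rational singularities. By Lemma \ref{lem: symplectic} it has symplectic singularities. The flat family $\M_Z$ has normal fibers, so it is normal, and Lemma \ref{lem: variation} gives $\Gamma(\M^\theta_\lambda,\mathcal O)=\C[\M_\lambda]$. This ring is a domain by \ref{subsec: integral}. So $\M^\theta_\lambda$ is non-empty and connected, hence irreducible, and (4) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: C}]
Let $(H,W)$ be a slice at the given point. It has a flat moment map, and the cone $\M_0(H,W)$ is normal if and only if it is normal at the vertex. So (1) follows from Theorem \ref{thm: A}, Lemma \ref{lem: nilpotent} and \eqref{eqn: inherit}.

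For (2), fix a nilpotent $e\neq0$ and put $L=L_e$. By the Jacobson--Morozov theorem, a reductive subgroup $H$ contains a conjugate of $L$ exactly when $\h$ contains a conjugate of $e$. The group $Z_G(L)L$ has finite index in $N_G(L)$. So by Lemma \ref{lem: Luna}, the points of $\M_0$ whose stabilizers have this property form the image of a finite map
\[ \M_0(Z_G(L),V^L)\longrightarrow\M_0 . \]
This image has dimension $2\md(Z_G(L),V^L)$ by Corollary \ref{cor: flat}. By Theorem \ref{thm: B}(1), $\M_0$ is reduced exactly when, for every balanced $e\ne0$, the image contains no irreducible component. All components have dimension $2\pp$, so (2) follows.
\end{proof}

\section{Quivers, Integration Formula and Quantization}\label{sec: applications}

\subsection{Quiver schemes}\label{subsec: quivers}
Let $Q$ be a quiver with dimension vector $\vv$ and Cartan matrix $C_Q$, and put $q(\vv)=\frac12\vv\cdot C_Q\vv$. Let $V$ be the representation space with a framing $\dd$, possibly zero. For a nilpotent $e\in\bigoplus_i\mathfrak{gl}(\vv_i)$, let $\vv^{(t)}$ be the dimension vector of $\ker e^t/\ker e^{t-1}$. This gives a decomposition $\vv=\vv^{(1)}+\cdots+\vv^{(r)}$ with $\vv^{(1)}\ge\cdots\ge\vv^{(r)}\neq0$, and all such decompositions occur. The maps from the $i$-th space to the $j$-th space which commute with $e$ form a space of dimension $\sum_t\vv_i^{(t)}\vv_j^{(t)}$. Hence
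\begin{align}\label{eqn: quiver}
\delta(e)=\dd\cdot(\vv-\vv^{(1)})-q(\vv)+\sum_{t=1}^rq(\vv^{(t)}).
\end{align}

First take $\dd=0$ and $G=\prod_i\GL(\vv_i)/\C^\times$, so that $\pp=\pp(\vv):=1-q(\vv)$. Then \eqref{eqn: quiver} reads
\[ \delta(e)=\pp(\vv)-\sum_t\pp(\vv^{(t)})+r-1 . \]
If $\mu$ is flat, then $\pp(\vv)\ge\sum_t\pp(\vv^{(t)})$ by \cite[Theorem 1.1]{CB1}. So $\delta(e)\ge r-1$, and only $0$ is balanced. Theorem \ref{thm: B} now gives the reducedness of all $\M^\theta_\lambda$, which is \cite[Theorem B]{Zhou}.

For special linear groups the reduction need not be normal \cite{GS}. Theorem \ref{thm: A} and Remark \ref{rmk: finite} give the following criterion.

\begin{corollary}
Let $G=\prod_i\SL(\vv_i)$. Then $\M_0$ is a normal variety of dimension $2\pp$ if and only if the right hand side of \eqref{eqn: quiver} is positive for every decreasing decomposition of $\vv$ with $r\ge2$.
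\end{corollary}

\subsection{Examples with non-zero balanced orbits}\label{subsec: examples}
Let $G=\SL_n$ with $n\ge2$, and let $V=(\C^n)^{\oplus N}$. For a nilpotent $e$ of rank $k$, \eqref{eqn: quiver} gives $\delta(e)\ge k(N-2n+k+1)$, with equality if $k=1$. So the conditions of Theorem \ref{thm: A} hold exactly when $N\ge2n-1$.

Now let $N=2n-2$, so that $\pp=(n-1)^2$. Matrices of rank $n$ have trivial stabilizers, and the orbits of matrices of rank $j<n$ form a family of dimension $j(N-j)\le\pp$. Hence $\mu$ is flat. The only non-zero balanced orbit is the minimal one, and for it $\md(Z_G(L_e),V^{L_e})=n(n-2)<\pp$. Thus $\M_0$ is reduced with exactly two components. These are the mesonic and baryonic branches of \cite{BCGHZ}.

Next let $G=\SL_2\times\C^\times$ and $V=\C^2\oplus\C^2$, where $\C^\times$ scales the first summand. Then $\pp=0$ and there are five orbits, so $\mu$ is flat. Two orbits have trivial type: the pairs of independent vectors, and the pairs of non-zero proportional vectors. By Proposition \ref{prop: length}, $\M_0=\Spec\C[\epsilon]/(\epsilon^2)$. So flatness does not imply reducedness even for a connected group acting on a cotangent bundle.

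\subsection{The integration formula}
The next statement extends the application to Nekrasov partition functions in \cite{Zhou} to all gauge groups.

\begin{corollary}
Assume that $\delta>0$ on $\g\setminus\{0\}$. Then every morphism $\M^\theta_\lambda\to\M_\lambda$ is birational, and
\[ \Big(\C[T^*V]\overset{L}{\otimes}_{\C[\g^*]}\C\Big)^G\simeq R\Gamma(\M^\theta_0,\mathcal O). \]
In particular, \eqref{eqn: integral} is the character of $\Gamma(\M^\theta_0,\mathcal O)$ for every $\theta$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem: variation} the morphism is surjective with connected fibers. Both varieties have dimension $2\pp$, so it is birational. The left hand side is $\C[\M_0]$ by flatness, and the right hand side is $\C[\M_0]$ by the same lemma.
\end{proof}

\subsection{Quantization}
Let $\mathcal D$ be the algebra of polynomial differential operators on $V$, filtered by order. For $\lambda\in Z$, let $\g_\lambda\subset\mathcal D$ consist of the operators $\xi_V-\lambda(\xi)$, where $\xi_V$ is the vector field of $\xi\in\g$. The quantum Hamiltonian reduction is $\mathcal A_\lambda=\mathcal D^G/(\mathcal D\g_\lambda)^G$. If $\mu$ is flat, the symbols of a basis of $\g_\lambda$ form a regular sequence, and $\operatorname{gr}\mathcal A_\lambda=\C[\M_0]$ (cf.\ \cite[Lemma 3.3.1]{Los}). For large representations, the second assertion below goes back to Schwarz \cite{Sch}.

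\begin{corollary}
Assume that $\delta>0$ on $\g\setminus\{0\}$. Then every $\mathcal A_\lambda$ is a Noetherian domain, and the kernel of the action of $\mathcal D^G$ on the field $\C(V)^G$ is $(\mathcal D\g_0)^G$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm: A}. Let $P\in\mathcal A_0$ be non-zero of order $n$, with symbol $s\in\C[\M_0]$. The scheme $\M_0$ is reduced, and by the proof of Theorem \ref{thm: B}(2) it is dominated by $C_S$ for the open stratum $S$. So $s(x,\phi)\ne0$ at a general point of $C_S$. By Rosenlicht's theorem, $\phi=df_x$ for some $f\in\C(V)^G$ which is regular at $x$ and vanishes there. Then $P(f^n)(x)=n!\,s(x,\phi)\ne0$, so $P$ acts non-trivially.
\end{proof}

\end{document}
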